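\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Non-trivial pairs of commuting integer matrices}
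\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a commuting pair of $n\times n$ matrices non-trivial if the two matrices and the identity are linearly independent. For every $n\ge3$ we determine the exponent of growth of the number of non-trivial integer pairs of height at most $T$. For $n\ge5$ this number is asymptotic to $c_nT^{n^2-2n+4}(\log T)^2$, which gives the second main term in the smoothed count of all commuting pairs. The proof passes to the joint spectrum and rests on an arithmetic form of Castelnuovo's bound for space curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $n\ge3$, and write $|X|$ for the largest absolute value of an entry of a matrix $X$. This paper is about the function
$$
N(T)=\#\{(X,Y)\in\M_n(\ZZ)^2: |X|,|Y|\le T,\ XY=YX\}.
$$
Call a pair \emph{trivial} if $I_n,X,Y$ are linearly dependent. Trivial pairs always commute, and they contribute $\asymp T^{n^2+1}$. Browning, Sawin and Wang \cite{BSW} proved that $N(T)\ll T^{n^2+2-2/(n+1)}$ and predicted that the true exponent is $n^2+1$. Chapman and Mudgal \cite{CM} confirmed this for $n=3$. They also gave an asymptotic formula for $2\times2$ matrices, where every commuting pair is trivial. Recently Luo, Song and Zeng \cite[Cor.~1.3]{LSZ} settled the general case, by showing that
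$$
N(T)=\frac{2(n+3)\zeta(n^2-2)}{(n+1)\zeta(n^2-1)}(2T)^{n^2+1}+O\big(T^{n^2+1-\frac1{n+1}}\big).
$$

Their main term counts the trivial pairs, which fill out an explicit family of lattices. What remains is the number $N^*(T)$ of non-trivial pairs counted by $N(T)$. For this, the best upper bound known to us is the error term above. In the other direction, the pairs $X=\diag(X',a)$, $Y=\diag(bI_{n-1},c)$ give
\begin{equation}\label{eq:lower}
N^*(T)\gg T^{n^2-2n+4}.
\end{equation}
The two exponents differ by almost $2n-3$. Our main result finds the true exponent for every $n$.

\begin{theorem}\label{thm:main}
Let $T\ge2$ and $\eps>0$.
\begin{enumerate}
\item If $n\ge5$, there is a constant $c_n>0$ such that
$$
N^*(T)=c_nT^{n^2-2n+4}(\log T)^2+O_n\big(T^{n^2-2n+4}\log T\big).
$$
\item If $n=4$, then $T^{12}\ll N^*(T)\ll_\eps T^{12+\eps}$.
\item If $n=3$, then $T^{8}\ll N^*(T)\ll_\eps T^{8+\eps}$.
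\end{enumerate}
\end{theorem}

Thus the exponent in \eqref{eq:lower} is sharp precisely when $n\ge4$. The constant $c_n$ is given in \eqref{eq:constant}. We do not obtain asymptotic formulae for $n=3$ or $4$.

The function $N(T)$ has jumps of order $T^{n^2}$, which conceal $N^*(T)$. Smoothing removes them and reveals a two-term expansion.

\begin{corollary}\label{cor:smooth}
Let $n\ge5$, and let $w$ be a smooth, compactly supported function on $\M_n(\RR)^2$. There are constants $c_0(w)$ and $c(w)$, which are positive if $w\ge0$ and $w(0)>0$, such that
$$
\sum_{\substack{X,Y\in\M_n(\ZZ)\\ XY=YX}}w\Big(\frac XT,\frac YT\Big)
=c_0(w)T^{n^2+1}+\Big(c(w)+O_{n,w}\Big(\frac1{\log T}\Big)\Big)T^{n^2-2n+4}(\log T)^2 .
$$
\end{corollary}

The new term comes from pairs for which the span of $I_n,X,Y$ contains a matrix of rank one. Most of our work goes into showing that the other pairs are fewer by a power of $T$.

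\begin{theorem}\label{thm:rank}
Let $n\ge5$ and $B\ge1$. The number of pairs counted by $N^*(T)$ for which no matrix $aX+bY+cI_n$ with $a,b,c\in\ZZ$ and $a^2+b^2\le B^2$ has rank one is
$$
O_{n,\eps}\big(T^{n^2-2n+4+\eps}(T^{-1/3}+B^{-3})\big).
$$
\end{theorem}

Unlike \cite{BSW,LSZ}, we use no exponential sums over finite fields. We sort the pairs by their joint spectrum, which we regard as a curve in $\Spec\ZZ[x,y]$. For a non-trivial pair, the projection of this curve to $\Spec\ZZ[x]$ should acquire many singularities, as in the theorems of Halphen and Castelnuovo on space curves. This gives two savings. Few matrices share the spectrum (\S\ref{sec:class}), and few characteristic polynomials are so singular (\S\ref{sec:poly}). Reducible spectra are treated in \S\ref{sec:spectra}, and the main term is extracted in \S\ref{sec:main}.

\section{Background on lattices and number fields}

Implied constants may depend on $n$, $w$ and $\eps$, and $\eps$ may change from line to line. We write $\|X\|$ for the operator norm of a matrix, and $\|\alpha\|$ for the largest modulus of a conjugate of an algebraic number. A matrix is \emph{regular} if its minimal and characteristic polynomials agree. Put
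$$
\nu=\binom{n-1}2,\qquad D=n^2-2n+4=\binom n2+\nu+3 .
$$
Quantities between $T^{-O(1)}$ and $T^{O(1)}$ will be confined to dyadic ranges, at the cost of a factor $T^\eps$, and written as powers of $T$. Relations between the exponents are understood up to $O(1/\log T)$.

We use the following standard facts \cite{Cassels}. Let a lattice have successive minima $\lambda_1\le\dots\le\lambda_r$ for some norm. Then $\prod\lambda_i$ is comparable to its covolume divided by the volume of the unit ball, and it has $\asymp\prod\max(1,B/\lambda_i)$ points of norm at most $B$. In a suitable basis these points fill a box, up to bounded factors in the sides. Hence a hypersurface of bounded degree contains a proportion $O(\lambda_r/B)$ of them.

Let $\rad(m)$ be the product of the primes dividing $m$, and let $\rad_M(m)$ be the product of those which do not divide $M$.

\begin{lemma}\label{lem:rad}
If $Q$ is square-free and $0<|M|\le B$, then
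$$
\sum_{m\le B,\ Q\mid m}\frac1{\rad(m)}\ll\frac{B^\eps}Q,\qquad
\sum_{m\le B}\frac1{\rad_M(m)}\ll B^\eps .
$$
\end{lemma}

\begin{proof}
We may assume that $Q\le B$. Insert the factor $(B/m)^\eps$ and drop the condition $m\le B$. The Euler factor at $p$ is $O(1/p)$ if $p\mid Q$ in the first sum, $O(1)$ if $p\mid M$ in the second, and $1+O(p^{-1-\eps})$ otherwise.
\end{proof}

Let $K$ be a number field of degree $n$. We call $(\alpha,\beta)\in K^2$ \emph{admissible} if $K=\QQ(\alpha)$ and the first $\min(n,5)$ of $1,\alpha,\beta,\alpha^2,\alpha\beta$ are linearly independent over $\QQ$. The first part of the next lemma is a case of the linear Kneser theorem \cite{HLX}. See \cite{Vem} for the use of such inequalities to compare successive minima.

\begin{lemma}\label{lem:kneser}
Suppose that $K=\QQ(\alpha)$ and that $W=\langle1,\alpha,\beta\rangle$ has dimension $3$. Then $\dim UW\ge\min(n,\dim U+2)$ for every non-zero $\QQ$-subspace $U\subset K$. Moreover, $(\alpha+s\beta,\beta)$ is admissible for all but $O(1)$ values of $s\in\QQ$.
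\end{lemma}

\begin{proof}
No proper non-zero subspace is stable under $\alpha$. So if the inequality fails, then $UW=U+\alpha U$ has dimension $j+1<n$, where $j=\dim U$. Imposed in turn on $\xi\in U$, each of the conditions $\alpha\xi\in U$, $\alpha^2\xi\in U,\dots$ is then one linear equation. Hence $U=\xi\langle1,\dots,\alpha^{j-1}\rangle$ for some $\xi$, and $\alpha^i\beta$ is a polynomial in $\alpha$ of degree at most $j$ for every $i<j$. As $j+1<n$, this forces $\beta\in\langle1,\alpha\rangle$, a contradiction.

It follows that $\alpha^2,\alpha\beta,\beta^2$ span a space of dimension at least $\min(n-3,2)$ modulo $W$. If $n=4$, then $(\alpha+s\beta)^2\in W$ for at most two values of $s$. If $n\ge5$, there is at most one quadratic relation modulo $W$, up to scalars, and $\alpha+s\beta$ need only avoid its factors. Finally, $\alpha+s\beta$ generates $K$ for all but $O(1)$ values of $s$.
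\end{proof}

Our main arithmetic input is the following estimate, which is proved in \S\ref{sec:poly}.

\begin{theorem}\label{thm:poly}
Let $n\ge4$, $0\le\tau\le1$ and $J\ge1$. Consider the orders $R$ in fields of degree $n$, and the admissible pairs $\alpha,\beta\in R$ with
$$
\|\alpha\|\le T,\qquad\|\beta\|\le T^{1-\tau},\qquad[R:\ZZ[\alpha]]\le J.
$$
Let $\mathcal F$ be the set of resulting pairs $(f,Q)$, where $f$ is the minimal polynomial of $\alpha$ and $Q=\rad[R:\ZZ[\alpha]]$. Then
$$
\sum_{(f,Q)\in\mathcal F}\frac1Q\ll T^\eps(T^\theta+J),\qquad
\theta=\begin{cases}5-\tau&\text{if }n=4,\\ \max(7,\frac{38}5-\tau)&\text{if }n=5,\\ \nu+1&\text{if }n\ge6.\end{cases}
$$
\end{theorem}

\section{Matrices in a conjugacy class}\label{sec:class}

Integer matrices with a fixed characteristic polynomial are counted in \cite{EMS,LSZ2}, and uniform bounds are studied in \cite{HOS,BGS,Hab}. We need a uniform bound which is sensitive to the conjugacy class and to reduction modulo primes. We prove it by passing to Hessenberg form and averaging over the group, the latter in the manner of Bhargava \cite{Bh}.

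\begin{proposition}\label{prop:class}
Fix a conjugacy class in $\M_n(\QQ)$ whose centralisers have dimension $c$. It contains $O(T^{(n^2-c)/2+\eps})$ integer matrices with $\|X\|\le T$, uniformly in the class. If the class is regular and $Q$ is square-free, then $O(T^{\binom n2+\eps}/Q)$ of these matrices are non-regular modulo every prime $p\mid Q$.
\end{proposition}

\begin{proof}
Let $f_r\mid\dots\mid f_1$ be the invariant factors, with $\deg f_s=d_s$. Put $i_s=1+d_1+\dots+d_{s-1}$ and $\mathcal I=\{i_1,\dots,i_r\}$. Let $\mathcal H$ be the set of integer matrices $H$ with the following properties: $h_{ij}=0$ for $j<i-1$; the entry $b_i=h_{i,i-1}$ vanishes exactly when $i\in\mathcal I$; and $f_s$ kills the submatrix $H^{(i_s)}$ formed by the rows and columns of index at least $i_s$. Row $i_s$ of such a matrix is determined by the rows below it. Indeed, the row of $f_s(H^{(i_s)})$ indexed by $i_s+d_s-1$ is a non-zero multiple of it, plus an expression in the lower rows.

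Write $g\in\GL_n(\RR)$ as $k\diag(t_1,\dots,t_n)u$, with $k$ orthogonal, $t_j>0$ and $u$ in the upper unitriangular group $U$. Put $\varpi(g)=\prod_{i\in\mathcal I}\prod_{j>i}t_j$. For a large constant $C$, let $\mathcal G$ be the set where $T^{-C}\le t_j\le T^C$ for all $j$, and $t_i\ll1$ for $i\in\mathcal I$. We claim that each $X$ to be counted satisfies
\begin{equation}\label{eq:flags}
\sum_{\substack{\gamma\in(\GL_n(\ZZ)\cap\mathcal G)/U(\ZZ)\\ \gamma^{-1}X\gamma\in\mathcal H}}\varpi(\gamma)\gg1 .
\end{equation}

To see this, we build the flag $(F_j)$ spanned by the columns of $\gamma$ one block at a time. Let $i=i_s$, and suppose that $F_{i-1}$ is $X$-stable and that the quotient has invariant factors $f_s,\dots,f_r$. The image of $\ZZ^n$ in the quotient has covolume $\prod_{j\ge i}t_j$ and is spanned by vectors of length at most $1$. It therefore has $\gg\prod_{j\ge i}t_j^{-1}$ vectors $v$ of length $O(1)$ with annihilator $f_s$, since the other vectors lie in at most $n$ proper subspaces. We extend the flag by $v,Xv,\dots,X^{d_s-1}v$. A given line contains $O(1/t_i)$ of these vectors, so the sum of $\prod_{j>i}t_j$ over the choices of $F_i$ is $\gg1$. Within a block we have $t_{j+1}\le Tt_j$, and always $t_1\cdots t_j\ge1$. Thus $\gamma\in\mathcal G$, and \eqref{eq:flags} follows.

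The right translates by $\GL_n(\ZZ)$ of a small neighbourhood of the identity are disjoint, and each $t_j$ varies by a bounded factor on them. After enlarging the constants in $\mathcal G$, we find that the number of $X$ is
\begin{equation}\label{eq:unfold}
\ll\int\varpi(t)\prod_{i<j}\frac{t_i}{t_j}\int_{U(\RR)/U(\ZZ)}
\#\Big\{H\in\mathcal H:(uHu^{-1})_{ij}\ll\frac{Tt_j}{t_i}\Big\}\,du\,\prod_j\frac{dt_j}{t_j},
\end{equation}
where $t$ runs over the diagonal matrices in $\mathcal G$.

Fix $t$ and the $b_i$, which are at most $T^{O(1)}$, and put $b=\prod_{i\notin\mathcal I}b_i$. Assign each prime $p\mid b$ to one index $i\notin\mathcal I$ with $p\mid b_i$. Then $H$ is block triangular modulo $p$, so the trace of $H^{(i)}$ is a sum of roots of $f_1\cdots f_r$ modulo $p$. Given the rows below row $i$, this leaves at most $2^n$ classes for $h_{ii}$ modulo $p$.

Let $h_i$, $h_i^*$ and $\xi_i$ be the parts in columns $\ge i$ of row $i$ of $H$, row $i$ of $H^*=uHu^{-1}$ and row $i-1$ of $u$. The identity $H^*u=uH$ gives
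$$
h_i^*u^{(i)}=h_i-b_i\xi_i+\eta_i,
$$
where $\eta_i$ depends only on row $i$ of $u$ and the rows of $H$ below row $i$. For $i=1,\dots,n$ in turn, we sum over $h_i$ and, if $i>1$, integrate $\xi_i$ over the unit cube. If $i\in\mathcal I$, there is at most one $h_i$. If $i\notin\mathcal I$, then $h_i-b_i\xi_i$ is distributed as Lebesgue measure times the density of the congruence conditions, because their moduli divide $b_i$. As $\det u^{(i)}=1$, the same holds for $h_i^*$. Hence the inner integral, for fixed $b_i$, is
$$
\ll\frac{T^\eps}{\rad(b)}\prod_{i\notin\mathcal I}\prod_{j\ge i}\frac{Tt_j}{t_i}.
$$
The powers of the $t_j$ in \eqref{eq:unfold} now combine to $\prod_{i\in\mathcal I}t_i^{n-i}\ll1$. The number of factors $T$ is $\binom{n+1}2-\sum sd_s=(n^2-c)/2$. We finish by summing over the $b_i$ with Lemma \ref{lem:rad}. For the second assertion we may assume that $Q\mid b$, since $H$ is regular modulo $p$ when $r=1$ and $p\nmid b$.
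\end{proof}

Together with Theorem \ref{thm:poly}, this disposes of irreducible pairs.

\begin{proposition}\label{prop:irred}
The number of non-trivial commuting integer pairs with $\|X\|,\|Y\|\le T$, for which $X$ has irreducible characteristic polynomial, is $O(T^{D+\eps})$ if $n=4$ and $O(T^{D-1/3+\eps})$ if $n\ge5$.
\end{proposition}

\begin{proof}
Such a pair lies in the order $R=K\cap\M_n(\ZZ)$ of the field $K=\QQ[X]$. Let $\rho_R(T)$ be the number of elements of $R$ of norm at most $T$. Let $V\le T$ be least such that the elements of norm at most $V$ generate $K$ and span a space of dimension at least $3$. We have $\rho_R(T)^2\ll(T/V)^{2n}\rho_R(V)^2$ and $2n<D-1$. So it suffices to bound $\sum\rho_R(T)^2$ over the orders with $V\asymp T$.

Let $X_0$ be a shortest non-scalar element of $R$, and write $\|X_0\|=T^{1-\tau}$ and $\rho_R(T)=T^{1+b}$. The elements of norm less than $V$ lie in a plane or in a proper subfield. Hence $b=\tau$ if $n\le5$ or if $X_0$ generates $K$, and $b\le(n/2-1)\tau$ in any case. By Lemma \ref{lem:kneser}, there are $\gg\rho_R(T)$ elements $X\in R$ of norm $O(T)$ such that $(X,X_0)$ is admissible. Each of them determines $R$. Thus our sum is $O(T^{1+b}\#\mathcal X)$, where $\mathcal X$ is the set of all these matrices $X$.

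The covolume of $R$ is $\gg T^n/\rho_R(T)$, and that of $\ZZ[X]$ is $O(T^{\binom n2})$. Therefore $[R:\ZZ[X]]\ll T^{\nu+b}$. Moreover, $X$ is non-regular modulo every prime dividing this index. By Proposition \ref{prop:class} and Theorem \ref{thm:poly}, our sum is
$$
\ll T^{1+b+\binom n2+\eps}(T^\theta+T^{\nu+b}).
$$
This is satisfactory if $n=4$, and also if $n\ge5$ and $b\le2/3$.

Now let $n\ge5$ and $b>2/3$. If $X_0$ generates $K$, then its class modulo scalars determines $R$. These orders contribute $O(T^{(1-b)(n^2-1)+2+2b})=O(T^{D-1})$. Otherwise $n\ge6$, and $X_0$ has degree $e$ with $2\le e\le n/2$. We translate $X_0$ to have bounded trace, choose its minimal polynomial, and apply Proposition \ref{prop:class}. This gives $O(T^{(1-\tau)L+\eps})$ choices for $X_0$, where
$$
L=\binom{e+1}2-1+\frac12\Big(n^2-\frac{n^2}e\Big)\ge\frac{n^2}4+2 .
$$
There are then $O(T^{n^2/e})$ choices for $X$ in its centraliser. We have $1+n^2/e+L\le3+3n^2/4$ by convexity in $e$, and $\tau L\ge11b/2$. The total exponent is therefore at most $3+3n^2/4-9b/2\le3n^2/4\le D-1$.
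\end{proof}

\section{Joint spectra}\label{sec:spectra}

A \emph{configuration} is a finite Galois-stable set $z$ of points $(\alpha,\beta)$, whose coordinates are algebraic integers of modulus at most $T$. We require that distinct points differ in both coordinates, and that the points of every non-collinear Galois orbit are admissible. Let $G\in\QQ[x]$ be the polynomial of degree less than $\#z$ with $G(\alpha)=\beta$ on $z$. Let $Q(z)$ be the product of the primes in its denominators. Then $Q(z')\mid Q(z)$ for $z'\subset z$, and $Q(z)=\rad[\ZZ[\alpha,\beta]:\ZZ[\alpha]]$ for a single orbit. For two points of $z$ and a prime ideal $\mathfrak p\nmid Q(z)$, we have
\begin{equation}\label{eq:cong}
\alpha\equiv\alpha'\bmod\mathfrak p\quad\Longrightarrow\quad\beta\equiv\beta'\bmod\mathfrak p .
\end{equation}
Put $\kappa(d)=\binom{d+1}2+1$.

\begin{lemma}\label{lem:orbits}
There are $O(T^{\kappa(d)+\eps})$ configurations which consist of one orbit of size $d$. The sum of $1/Q(z)$ over the non-collinear ones is $O(T^{\kappa(d)-d+\eps})$ if $d\ge4$, and $O(T^{\kappa(3)-2+\eps})$ if $d=3$.
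\end{lemma}

\begin{proof}
We may take $d\ge2$. Let $K=\QQ(\alpha)$, and let $\rho_K(T)$ count the $\xi\in\cO_K$ with $\|\xi\|\le T$. For the first assertion we bound $\sum_K\rho_K(T)^2$ by Schmidt's method \cite{Sch}. Let $V$ be the size of a smallest integral generator of $K$. For a small constant $c>0$, the integers of size at most $cV$ generate a proper subfield $F$, of degree $e=d/m$ say. Then $\rho_K(T)\ll(T/V)^d\rho_F(V)$. There are $O(V^{e\binom{m+1}2})$ monic polynomials of degree $m$ over $\cO_F$ whose roots have size $O(V)$. Translating the generator, we see that each $K$ accounts for $\gg\rho_F(V)$ of them. Each $F$ has $\gg\rho_F(V)$ generators of size $O(V)$, so $\sum_F\rho_F(V)\ll V^{\binom{e+1}2}$. The assertion follows, since $2d$ and $\binom{e+1}2+e\binom{m+1}2$ are both at most $\kappa(d)$.

We turn to the weighted sum, and write $|\disc K|=T^{2g}$ and $\rho_K(T)=T^{1+b}$. For fixed $K$, there are $O(T^{1+\eps})$ elements $\alpha$ of given discriminant. Indeed, each difference of conjugates divides the discriminant in the normal closure, so it generates one of $O(T^\eps)$ ideals. The logarithmic embeddings of the generators of size at most $2T$ lie in a cube of side $O(\log T)$, with $O(1)$ of them in any unit cube. The differences and the trace determine $\alpha$. By \eqref{eq:cong} we have $Q(z)\ge\rad_{\disc\beta}(\disc\alpha)$. Summing first over $\alpha$ with Lemma \ref{lem:rad}, we find that our sum is
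\begin{equation}\label{eq:fields}
\ll T^{2+b+\eps}\,\#\{K\}.
\end{equation}
Here $\#\{K\}\ll T^{2g+\eps}$ for $d\le4$ by \cite{DH,Baily,Bh}, and $\#\{K\}\ll T^{g(d+2)/2}$ in general by \cite{Sch}.

Let $1=T^{\lambda_0}\le\dots\le T^{\lambda_{d-1}}$ be the minima of $\cO_K$. Then $g=\sum\lambda_i$ and $1+b=\sum\max(0,1-\lambda_i)$. Thus $b\ge d-1-g$, with equality if $\lambda_{d-1}\le1$. Let $\phi$ be a non-zero functional which kills the first $d-1$ minimal vectors. As in \cite{BSTTTZ}, the non-degeneracy of the form $\phi(xy)$ gives $\lambda_i+\lambda_{d-1-i}\ge\lambda_{d-1}$. Pairing the terms, we see that $b\le d/2-1$ if $\lambda_{d-1}>1$.

Let $d\ge4$. If $b\le\min(d-3,\frac{d-1}2)$, then $b\le g$. We apply Theorem \ref{thm:poly} with $\tau=0$ and $J\asymp T^{\binom d2-g}$, and multiply by the number of $\beta$. This gives the exponent
$$
1+b+\max\Big(\binom{d-1}2+2,\binom d2-g\Big)\le\binom d2+1=\kappa(d)-d .
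$$
Otherwise $b>d/2-1$, so that $g=d-1-b$. Then \eqref{eq:fields} gives the exponent $8-b\le7$ if $d=4$. It gives $d+1+gd/2\le\binom d2+1$ if $d\ge5$, since $g\le\frac{d-1}2$.

Finally let $d=3$, so that $b=2-g$. If $g\le1$, then \eqref{eq:fields} is $O(T^{5+\eps})$. Otherwise the order $S=\ZZ[\alpha,\beta]$ has $\Delta=|\disc S|^{1/2}\ge T$. Given $S$ and $\alpha$, there are $O(T^3/\Delta)$ choices for $\beta$. Write $\alpha=k\alpha_0+l$, with $k,l\in\ZZ$ and $\alpha_0$ primitive in $S/\ZZ$, and put $a=[S:\ZZ[\alpha_0]]$. Then $Q(z)=\rad(ka)$, and $l$ takes $O(T)$ values. By Lemma \ref{lem:rad}, it suffices to show that each $a$ arises from $O(T^{1+\eps}\Delta)$ pairs $(S,\alpha_0\bmod\ZZ)$.

By the Delone--Faddeev correspondence \cite{DF}, such a pair comes from an integral binary cubic form with coefficients $a,a_1,a_2,a_3$, where $0\le a_1<3a$. Up to sign and translation, $\alpha_0$ is a root of $x^3+a_1x^2+aa_2x+a^2a_3$. The integers $P=a_1^2-3aa_2$ and $W=2a_1^3-9aa_1a_2+27a^2a_3$ satisfy
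$$
|4P^3-W^2|=27a^2\Delta^2 .
$$
The set of conjugates of $\alpha_0$ has diameter $U\asymp|P|^{1/2}+|W|^{1/3}$. Since $1,\alpha_0,\beta$ are independent, we have $\Delta/T\ll U\ll T$. Also $a\ll U^3/\Delta\ll U^2$, so there are $O(U^2)$ choices for $(a_1,a_2)$. The displayed identity then confines $W$ to two intervals of length $O(a^2\Delta^2/U^3)$, which leaves $O(1+\Delta^2/U^3)$ choices for $a_3$. The total is $O(U^2+\Delta^2/U)=O(T\Delta)$.
\end{proof}

The \emph{height} of a rational line will mean the length of its primitive direction vector.

\begin{lemma}\label{lem:config}
Consider configurations $z$ with orbits $z_1,\dots,z_k$ of sizes $d_1,\dots,d_k$, where $k\ge2$. On each of the following sets, the sum of $1/Q(z)$ is $O(T^{\sum\kappa(d_i)-\sigma+\eps})$.
\begin{enumerate}
\item[(a)] All configurations, with $\sigma=k-1$.
\item[(b)] Those where $z_1$ is not collinear, with $\sigma=3$ if $d_1=3$ and $\sigma=d_1+1$ if $d_1\ge4$.
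\item[(c)] For $d_1\ge3$, those where $z_1$ lies on a line but $z$ does not, with $\sigma=d_1$.
\item[(d)] For $k=2$, $d_1\ge3$ and $d_2=1$, those where $z$ lies on a line, with $\sigma=1$.
\item[(e)] For $k=d_1=d_2=2$, those where $z$ is not collinear, with $\sigma=2$.
\end{enumerate}
If the line has height $\gg B$, we gain a further factor $B^{-3}$ in \textup{(d)}, and in \textup{(c)} when $d_1\ge4$.
\end{lemma}

\begin{proof}
Let $f_i$ be the minimal polynomial of the first coordinate on $z_i$. Fix $z_1$, and fix each other $z_i$ up to integral horizontal translation, in one of $O(T^{\kappa(d_i)-1+\eps})$ ways. Let $M$ be $Q(z_1)$ times the discriminant of the second coordinates of $z$. By \eqref{eq:cong}, we have $Q(z)\ge Q(z_1)\rad_M(m)$, where $m=\prod_{i\ge2}\Res(f_1,f_i)$. Each non-zero value of $m$ arises from $O(T^\eps)$ translations. So the sum over the translations is $O(T^\eps/Q(z_1))$ by Lemma \ref{lem:rad}. Now (a) and (b) follow from Lemma \ref{lem:orbits}.

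Let $z_1$ have size $d\ge2$ and lie on the line $ux-vy=c$ of height $A$, with $u,v$ coprime. Then $z_1$ consists of the conjugates of $(a_0,b_0)+\vartheta(v,u)$, where $a_0,b_0\ll T$ are integers and $\vartheta$ is an algebraic integer of bounded trace with $\|\vartheta\|\ll T/A$. Hence there are $O(T^2A^2(T/A)^{\binom{d+1}2-1})$ such orbits. This gives (d), since the remaining point has $O(T)$ positions.

For (c), fix everything except the constant term of the minimal polynomial of $\vartheta$. Let $(\xi,\eta)\in z$ be off the line, and let $M\ne0$ be the norm of $u\xi-v\eta-c$. The norm $m$ of $f_1(\xi)$ is a non-constant polynomial in the remaining variable, and $Q(z)\ge\rad_M(m)$ by \eqref{eq:cong}. So the sum over this variable is $O(T^\eps)$. The other data for $z_1$ can be chosen in $O(T^{\binom d2+1}A^{3-\binom d2})$ ways, which proves (c).

In (e), let the two lines have directions $(v_i,u_i)$ and heights $A_1\le A_2$. We have $Q(z_i)=\rad(v_i)$. The same argument, with $Mv_1v_2$ in place of $M$, bounds the sum over the constant term for $z_1$ by $T^\eps/\rad(v_1v_2)$. The sum over $v_1,v_2$ is then $O(T^\eps)$. The remaining data can be chosen in $O(T^4A_1A_2(T/A_2)^2)=O(T^6)$ ways.
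\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}, and of the upper bounds for $n=3,4$]
We replace $(X,Y)$ by $(X+sY,X+s'Y)$ for suitable bounded integers $s\ne s'$, and enlarge $T$ by a constant factor. In this way we arrange two things. First, by Lemma \ref{lem:kneser}, the set $z$ of joint eigenvalues is a configuration. Secondly, on each joint generalised eigenspace, $X$ has the Jordan type $\lambda$ of a general member of the pencil spanned by $X$ and $Y$.

Let $X',Y'$ be the nilpotent parts of $X,Y$ on such an eigenspace, and put $m=|\lambda|$. Then $Y'$ is tangent to the conjugacy class of $X'$, so it is trace-orthogonal to the centraliser of $X'$. It therefore lies in the radical of this algebra. The centraliser has dimension $c=\sum(\lambda'_j)^2$, where $\lambda'$ is the conjugate partition. Its radical has dimension $c-\sum m_j^2$, where $m_j$ is the number of parts of $\lambda$ equal to $j$. Put
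$$
e(\lambda)=\Big(c-\sum m_j^2\Big)-\frac{c-m}2=\frac{c+m}2-\sum m_j^2 .
$$

Let $z$ have orbits $z_1,\dots,z_k$, of sizes $d_i$ and Jordan types $\lambda^{(i)}$. We choose $z$, then $X$ by Proposition \ref{prop:class}, and then $Y$, which lies in a known translate of the radical. The number of pairs with given $d_i$ and $\lambda^{(i)}$ is thus
\begin{equation}\label{eq:W}
\ll T^{\binom n2+W-\sigma+\eps},\qquad W=\sum_iw_i,\qquad w_i=\kappa(d_i)+d_ie(\lambda^{(i)}),
\end{equation}
with $\sigma=0$. If $X$ is regular modulo $p$, then $Y\in\ZZ_{(p)}[X]$ and so $p\nmid Q(z)$. Hence, when $X$ is regular, we may weight $z$ by $1/Q(z)$ and take $\sigma$ from Lemma \ref{lem:config}.

We have $e(1)=0$, $e(2)=1$ and $e(1,1)=-1$, while $e(\lambda)\le2$ for $m=3$. For $m\ge4$ we claim that $e(\lambda)\le\binom{m-1}2$. This is immediate for $(1^m)$ and $(2,1^{m-2})$. For other partitions $c\le(m-2)^2+4$, which suffices if $\sum m_j^2\ge3$. In the remaining cases $\lambda=(m)$ and $e=m-1$, or $\lambda=(m-j,j)$ with $2j<m$ and $e=m+j-2$. This proves the claim.

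Put $n_i=d_i|\lambda^{(i)}|$. If $|\lambda^{(i)}|\ge2$, these values give $w_i\le\binom{n_i-1}2+3$, with strict inequality for $n_i\ge5$. In all cases $w_i\le\kappa(n_i)$. Note also that $\kappa(x)+\kappa(y)=\kappa(x+y)+1-xy$.

Let $n\ge5$. We aim for $W-\sigma\le\nu+2$, which makes \eqref{eq:W} $O(T^{D-1+\eps})$.

\emph{Repeated eigenvalues.} Suppose that $|\lambda^{(i)}|\ge2$. If $n_i=n$, then $W\le\nu+2$. Otherwise
\begin{equation}\label{eq:repeated}
W\le\binom{n_i-1}2+3+\kappa(n-n_i)=\nu+4-(n_i-2)(n-n_i).
\end{equation}
This suffices if $n_i\ge3$. If $n_i=2$ and $\lambda^{(i)}=(1,1)$, then $w_i=1$ and again $W\le\nu+2$. So we may assume that every repeated eigenvalue is rational of type $(2)$. Then $X$ is regular and $W\le\nu+4$. If $k\ge3$, we use (a). If $k=2$, the other orbit has size $n-2\ge3$, and (b) or (c) suffices unless $z$ lies on a line $ux-vy=c$. In that case $uX-vY-cI_n$ is a non-zero nilpotent element of $\QQ[X]$, and so has rank one. By hypothesis the line has height $\gg B$, and (d) gives $O(T^{D+\eps}B^{-3})$.

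\emph{Simple eigenvalues.} Here $z$ is not collinear, as the pair is non-trivial. Proposition \ref{prop:irred} covers $k=1$. Suppose that $k\ge2$ and that the sizes are not $(n-1,1)$. Then $W\le\kappa(n-2)+\kappa(2)=\nu+5$. If some $d_i\ge3$, then (b) or (c) gives $\sigma\ge3$. If not, then $W=2n$ and $k\ge3$, so (a) suffices. For sizes $(n-1,1)$ we have $W=\nu+n+2$, and (b) suffices unless the large orbit lies on a line $ux-vy=c$. Then $uX-vY-cI_n$ has rank one, and (c) gives $O(T^{D+\eps}B^{-3})$. This proves Theorem \ref{thm:rank}.

For $n=4$ we need $W-\sigma\le6$. With repeated eigenvalues, the same argument gives $W\le6$ unless $X$ is regular, $k\ge2$ and $W=7$, where (a) applies. With simple eigenvalues, we use Proposition \ref{prop:irred} for $k=1$. For sizes $(3,1)$ we have $W=9$, and use (b) or (c). Otherwise $W=8$, and we use (e) or (a).

For $n=3$ we need $W-\sigma\le5$. With repeated eigenvalues $W\le5$ already. With simple eigenvalues and $k\ge2$ we have $W=6$, and use (a). For $k=1$ we use the weighted sum in Lemma \ref{lem:orbits}.
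\end{proof}

\section{Rank one matrices and proof of the main result}\label{sec:main}

Let $n\ge5$, and let $w$ be either the indicator function of $|X|,|Y|\le1$ or a smooth function of compact support. We sum $w(X/T,Y/T)$ over the non-trivial commuting pairs. We apply Theorem \ref{thm:rank} with $B=T^{1/9}$. This leaves the pairs for which
\begin{equation}\label{eq:pencil}
aX+bY=kZ+cI_n,\qquad Z=uv^t,
\end{equation}
where $k\ne0$, the vectors $(a,b)\in\ZZ^2$ and $u,v\in\ZZ^n$ are primitive, and $A=\sqrt{a^2+b^2}\le T^{1/9}$. Here $k$ and $c$ are necessarily integers. Let $h$ be the product of the Euclidean lengths of $u$ and $v$. Since $c$ is an eigenvalue of $aX+bY$, we have $c\ll TA$ and $kh\ll TA$. We now sum over lattices, much as in Katznelson's count of singular matrices \cite{Kat}.

The integer matrices commuting with $Z$ form the lattice $\ZZ I_n\oplus L$, where
$$
L=\{M\in\M_n(\ZZ):Mu=0,\ v^tM=0\}=v^\perp\otimes u^\perp .
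$$
The lattice $L$ has rank $(n-1)^2$ and covolume $h^{n-1}$. Its minima are comparable to the products $\mu_i\mu_j'\ll h$ of the minima of $v^\perp$ and $u^\perp$. Let $\Lambda$ be the lattice of integer pairs which commute with $Z$ and satisfy \eqref{eq:pencil} for some $k,c\in\ZZ$. All these pairs commute. Choose integers $a',b'\ll A$ with $ab'-a'b=1$, and put $W=a'X+b'Y$. Then $(k,c,W)$ identifies $\Lambda$ with $\ZZ^2\times(\ZZ I_n\oplus L)$. Thus $\Lambda$ has rank $D$, and its minima are $O(Ah)$. Moreover,
\begin{equation}\label{eq:shear}
A^2W=(aa'+bb')(aX+bY)+(aY-bX).
\end{equation}

Suppose first that $T/A<h\ll TA$. There are $O(T^2A^2/h)$ choices for $(k,c)$ with $k\ne0$, and \eqref{eq:shear} confines $W$ to a ball of radius $O(T/A)$. Consider the indices $(i,j)$ with $\mu_i\mu'_j>T/A$. If two of them differed in both coordinates, we would have $h\gg(T/A)^2$, which is false for large $T$. So there are at most $n-1$ of them, and each has $\mu_i\mu_j'\ll A^2\cdot T/A$. The number of pairs is therefore
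$$
\ll T^DA^{2(n-1)-n(n-2)}h^{-n}\le T^DA^{-7}h^{-n}.
$$
The sum of $h^{-n}$ over the $u,v$ in this range is $O(\log T\log2A)$, so the total is $O(T^D\log T)$.

Now let $h\le T/A$. Put
$$
\Phi(a,b;u,v)=\int w\Big(\frac{aP-bP'}A,\frac{bP+aP'}A\Big)\,dx_1\,dx_2\,dx_3\,dM,
$$
where $P=x_1Z/h+x_2I_n$ and $P'=x_3I_n+M$, and $M$ runs over $L\otimes\RR$ with its Euclidean measure. This is a Lipschitz function of the directions of $(a,b)$, $u$ and $v$. By \eqref{eq:shear}, the density of $\Lambda$ in these coordinates is $A^{-n(n-2)}h^{-n}$. Hence
$$
\sum_{(X,Y)\in\Lambda}w\Big(\frac XT,\frac YT\Big)=\frac{T^D}{A^{n(n-2)}h^n}\Big(\Phi(a,b;u,v)+O\Big(\frac{Ah}T\Big)\Big).
$$

Every matrix commutes with a regular matrix. So the points where $k=0$ or $W$ is non-regular lie on a hypersurface of bounded degree, and they may be discarded within the error term. The other points are non-trivial pairs. For them, the only matrices of rank one in the span of $I_n,X,Y$ are the multiples of $Z$. Otherwise $W$ would be a scalar plus a matrix of rank at most $2$, and so would be non-regular. Each such pair therefore determines $u$, $v$ and $(a,b)$ up to eight choices of sign.

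The error terms sum to $O(T^D\log T)$. For a Lipschitz function $\phi$ of the direction of $u$, M\"obius inversion gives
$$
\sum_{u\text{ primitive},\ \|u\|\le H}\frac{\phi(u)}{\|u\|^n}=\frac{\log H}{\zeta(n)}\int_{S^{n-1}}\phi+O(1).
$$
We apply this to $v$, and then to $u$ with partial summation. The weighted number of non-trivial pairs is found to be $c(w)T^D(\log T)^2+O(T^D\log T)$, where
\begin{equation}\label{eq:constant}
c(w)=\frac1{16\zeta(n)^2}\sum_{\gcd(a,b)=1}(a^2+b^2)^{-n(n-2)/2}\int_{S^{n-1}}\int_{S^{n-1}}\Phi(a,b;u,v)\,du\,dv .
\end{equation}
This is positive if $w\ge0$ and $w(0)>0$. Taking $w$ to be the indicator function proves Theorem \ref{thm:main}(1).

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
It remains to count the trivial pairs. They form the union, over primitive $\pm(a,b)$, of the lattices $aX+bY\in\ZZ I_n$. Any two of these meet in the scalar pairs. Each lattice has rank $n^2+1$, covolume $\asymp A^{n^2-1}$ and minima $O(A)$, and its non-scalar points have length $\gg A$. So only $A\ll T$ matters. By Poisson summation, the weighted count of the non-scalar points equals the corresponding integral up to $O(T^2)$. Summing over $(a,b)$ and completing the sum gives $c_0(w)T^{n^2+1}+O(T^4)$.
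\end{proof}

In view of \eqref{eq:lower} and \S\ref{sec:spectra}, only the lower bound for $n=3$ is left in Theorem \ref{thm:main}. There are $\gg T^4$ pairs of primitive vectors $x,y\in\ZZ^2$ of length at most $T$ with $m=|\det(x,y)|\gg T^2$. For each of them, put
$$
\Gamma=\ZZ x+\ZZ y=\ZZ x+m\ZZ^2=\ZZ y+m\ZZ^2 .
$$
The additive map $(X',Y')\mapsto(X'y-Y'x,\,X'y\bmod\Gamma)$ takes $O(T^6)$ values on the pairs in $\M_2(\ZZ)^2$ of height at most $T$. So its kernel has $\gg T^2$ elements of height at most $2T$. Such $X',Y'$ preserve $\Gamma$, and they commute on the cyclic group $\ZZ^2/\Gamma$. Hence $Y'X'-X'Y'=xs-yr$ for integer row vectors $r,s\ll T$. Put
$$
X=\begin{pmatrix}0&r\\x&X'\end{pmatrix},\qquad Y=\begin{pmatrix}0&s\\y&Y'\end{pmatrix}.
$$
The last two rows of $XY-YX$ vanish. This matrix is also trace-orthogonal to $I_3,X,Y$, whose first columns are independent, so it is zero. Adding scalars to $X$ and $Y$, we obtain $\gg T^8$ non-trivial commuting pairs of height $O(T)$.

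\section{Polynomials of large index}\label{sec:poly}

In this section we prove Theorem \ref{thm:poly}. For each $(f,Q)\in\mathcal F$ we fix $R,\alpha,\beta$ as in the statement, and put $K=\QQ(\alpha)$ and $\cA=\ZZ[\alpha]$. We shall sort the pairs $(f,Q)$ into cells, according to the singularities of the curve $f=0$ in $\Spec\ZZ[x]$ and the clustering of the complex roots of $f$. We then count the cells, and the polynomials in each. This imitates the classical count of plane curves with prescribed singularities.

A \emph{finite point} is a closed point $P$ of $\Spec\ZZ[x]$, or a point infinitely near to one. Let $N_P$ be the size of its residue field $\mathbb F_P$, and let $k_P$ be the multiplicity at $P$ of the strict transform of $f=0$. We have the proximity inequality
\begin{equation}\label{eq:prox}
k_P\ge\sum_{P'}[\mathbb F_{P'}:\mathbb F_P]\,k_{P'},
\end{equation}
where $P'$ runs over the points on the exceptional curve of $P$ and on its strict transforms.

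The trace dual of $\cA$ is $f'(\alpha)^{-1}\cA$, so the map $\mathfrak b\mapsto(\cA:\mathfrak b)$ on fractional ideals preserves indices. In particular, $\mathfrak c=\{g\in\ZZ[x]:g(\alpha)R\subset\cA\}$ has index $[R:\cA]$ in $\ZZ[x]$. A \emph{base point} of $\mathfrak c$ is a finite point where it generates a non-principal ideal. Let $\cK_0$ be the set of base points with $k_P\ge2$. These lie over primes dividing $Q$, and their predecessors also belong to $\cK_0$. By the Hoskin--Deligne formula \cite[Thm.~3.1]{Lip1}, the integral closure of $\mathfrak c$ has index $\prod N_P^{r_P(r_P+1)/2}$, where $P$ runs over the base points and the $r_P$ are positive integers. Hence
\begin{equation}\label{eq:HD}
\prod_{P\in\cK_0}N_P\le J .
\end{equation}

Blow up all the points of $\cK_0$. Let $E_P$ be the total transform of the exceptional curve of $P$, and let $\Spec S$ be the strict transform of $\Spec\cA$. We use the classical formulae for such blow-ups (see \cite[Ch.~9]{Liu} for arithmetic surfaces). The divisor $E_P$ cuts out an invertible ideal of $S$ of index $N_P^{k_P}$. By adjunction, the conductor of $\cA\subset S$ is cut out by $\sum(k_P-1)E_P$, and its index in $S$ is $[S:\cA]^2$. Thus, if $\mathfrak a\subset S$ is cut out by $\sum k_PE_P$, then
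\begin{equation}\label{eq:noether}
[S:\cA]=\prod_{P\in\cK_0}N_P^{\binom{k_P}2},\qquad[S:\mathfrak a]=\prod_{P\in\cK_0}N_P^{k_P^2}.
\end{equation}

\begin{lemma}\label{lem:cyclic}
We have $R\subset S$. Every $\xi\in S$ satisfies
$[\cA+\cA\xi:\cA]\le\prod_{P\in\cK_0}N_P^{\lfloor k_P^2/4\rfloor}$.
\end{lemma}

\begin{proof}
At each maximal ideal of $S$, either $S$ is regular or $\mathfrak cS$ is principal. Since $\mathfrak cS$ is stable under $R$, the local ring contains $R$ in both cases.

Write $k_P-1=u_{1,P}+u_{2,P}$, with two integers differing by at most $1$. Let $\mathfrak b_i\subset\ZZ[x]$ consist of the functions whose divisor contains $\sum u_{i,P}E_P$. Imposing these conditions one point at a time, we see that $\mathfrak b_i$ has index at most $\prod N_P^{u_{i,P}(u_{i,P}+1)/2}$. The two exponents add up to $\lfloor k_P^2/4\rfloor$. Now $[\cA+\cA\xi:\cA+\mathfrak b_1\xi]$ is at most the index of $\mathfrak b_1$. As $\mathfrak b_1\mathfrak b_2$ maps into the conductor, we have $\cA+\mathfrak b_1\xi\subset(\cA:\mathfrak b_2\cA)$. By duality, $[\cA+\mathfrak b_1\xi:\cA]$ is at most the index of $\mathfrak b_2$.
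\end{proof}

\begin{lemma}\label{lem:clusters}
For fixed $Q$, the sum of $\prod_{P\in\cK_0}N_P^{-1}$ over all possible sets $\cK_0$, with their multiplicities, is $O(T^\eps)$. This remains true if we fix a primitive linear polynomial $\ell_0$ and omit the factors for the points on $\ell_0=0$ and its strict transforms.
\end{lemma}

\begin{proof}
Both $Q$ and $\prod N_P$ are at most $[R:\cA]\le T^{O(1)}$. So it suffices to insert the factor $\prod N_P^{-\eps}$ and obtain the bound $O(1)$ over each prime $p$. The curve meets the fibre over $p$ with total multiplicity $n$. By \eqref{eq:prox}, the points of $\cK_0$ over $p$ therefore form $O(1)$ chains, on each of which $k_P$ and $N_P=N\le p^n$ are constant. Each of the first two points of a chain has at most $N+1$ positions. Each later point is a rational point of the latest exceptional line. By \eqref{eq:prox} it avoids the previous exceptional curve, so it has at most $N$ positions. A chain of length $l$ thus contributes $O(N^{-\eps l})$, which is summable.

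The points over $p$ which lie on $\ell_0=0$ are determined by their number. This number has $O(\prod N_P^{\eps/2})$ possible values, which gives the second assertion.
\end{proof}

Let $\alpha_1,\dots,\alpha_n$ be the roots of $f$. At \emph{level} $l\ge1$, join $i$ to $j$ if $|\alpha_i-\alpha_j|\le2^{-l}T$. An \emph{infinite point} $P$ is a level together with a connected component of size $k_P\ge2$, and we put $N_P=2$. Starting from $\cK_0$, we add the infinite points level by level. We stop as soon as $\prod N_P\ge T^{n^2/4}$, or when none remain. Call the resulting set $\cK=\cK_0\cup\cK_\infty$, and write
$$
T^q=\prod_{P\in\cK}N_P,\qquad T^s=\prod_{P\in\cK}N_P^{\binom{k_P+1}2}.
$$
Then $s\ge3q$, and $T^q\ll T^{n^2/4}+J$ by \eqref{eq:HD}. Let $l_{ij}$ be the number of points of $\cK_\infty$ which contain both $i$ and $j$. Put $r_{ij}=2^{-l_{ij}}T$ and $r_i=\min_{j\ne i}r_{ij}$. Then $|\alpha_i-\alpha_j|\ll r_{ij}$. If $q<n^2/4$, then all infinite points are present and $|\alpha_i-\alpha_j|\asymp r_{ij}$.

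There are $O(T^\eps)$ possibilities for $\cK_\infty$ and for the action of complex conjugation on the indices. Fix these. The vector of roots then lies in a fixed real form of $\CC^n$, which we tile by boxes of side $r_i$ in the real and imaginary parts of the $i$th coordinate. A box has volume $\asymp T^n\prod_{\cK_\infty}2^{-k_P}$. Choose a tree on $\{1,\dots,n\}$ in which each point of $\cK_\infty$ spans a subtree. The boxes which occur lie in the region where $\xi_1\ll T$ and $\xi_i-\xi_j\ll r_{ij}$ along the edges. These $n$ linear forms have determinant $\pm1$, so the region has volume $O(T^n\prod_{\cK_\infty}2^{1-k_P})$. Hence $O(\prod_{\cK_\infty}N_P)$ boxes occur.

A \emph{cell} consists of the pairs $(f,Q)$ with given $Q$, $\cK$, multiplicities and box. By Lemma \ref{lem:clusters}, the non-empty cells with a given value of $q$ satisfy
\begin{equation}\label{eq:cells}
\sum_{\text{cells}}Q^{-1}\ll T^{q+\eps}.
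\end{equation}

To count the members of a cell, fix one of them, $f$ say. Any member $\tilde f$ is determined by $\tilde f(\alpha)$. This element lies in $\mathfrak a$, and $\tilde f(\alpha_i)\ll\varrho_i$, where $\varrho_i=r_i\prod_{j\ne i}r_{ij}$. Let $T^{\mu_1}\le\dots\le T^{\mu_n}$ be the minima of $\mathfrak a$ for the norm $\max|\xi_i|/\varrho_i$. The size of the cell is then
\begin{equation}\label{eq:cellsize}
\ll\max_{0\le j\le n}T^{-\mu_1-\dots-\mu_j}.
\end{equation}

\begin{lemma}\label{lem:clifford}
We have $\mu_1\ge4q/n-n$. If $q<n^2/4$, then
$$
-\mu_1-\dots-\mu_j\le\frac jn\Big(\binom{n+1}2-s\Big)+u_j,\qquad
u_j=\frac1n\sum_{i\le j<k}\Big\lceil\frac{k-i}2\Big\rceil .
$$
\end{lemma}

\begin{proof}
We have $\prod\varrho_i=T^{n^2}\prod_{\cK_\infty}2^{-k_P^2}$. The field norm of a non-zero element of $\mathfrak a$ has absolute value at least $[S:\mathfrak a]$. Since $k_P^2\ge4$, the first assertion follows from \eqref{eq:noether}.

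Let $q<n^2/4$. Then
\begin{equation}\label{eq:disc}
|\disc f|^{1/2}\asymp T^{\binom n2}\prod_{P\in\cK_\infty}2^{-\binom{k_P}2},
\end{equation}
and \eqref{eq:noether} gives $\sum\mu_i=s-\binom{n+1}2$. By Lemma \ref{lem:cyclic}, the lattice $\mathfrak a$ is stable under $\alpha$ and $\beta$, which increase norms by a factor at most $T$. We apply Lemma \ref{lem:kneser} to the span of the first $i$ minimal vectors. This gives $\mu_{\min(i+2,n)}\le\mu_i+1$, so that $\mu_k-\mu_i\le\lceil(k-i)/2\rceil$ for $i<k$. It remains to use the identity
$$
-\sum_{i\le j}\mu_i=-\frac jn\sum_{i\le n}\mu_i+\frac1n\sum_{i\le j<k}(\mu_k-\mu_i).
$$
\end{proof}

In particular, the cells with $q\ge n^2/4$ have size $O(1)$. By \eqref{eq:cells} they contribute $O(T^\eps(T^{n^2/4}+J))$, which is satisfactory. From now on we assume that $q<n^2/4$. The next lemma is our version of Castelnuovo's bound.

\begin{lemma}\label{lem:castelnuovo}
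If $n\ge5$, then $s\ge q+2m$, where $m=2n-6+2\tau$.
\end{lemma}

\begin{proof}
Let $W_j$ be the span of the monomials $\alpha^i$ and $\alpha^i\beta$ of total degree at most $j$. Admissibility gives $\dim W_2=5$. Since $W_{j+1}=W_j+\alpha W_j$ for $j\ge1$, the spaces grow strictly until they fill $K$. So $1,\alpha,\beta,\alpha^2,\alpha\beta$ extend to a basis of such monomials, whose degrees sum to at most
$$
1+1+2+2+\sum_{j=3}^{n-3}j=\binom n2-(2n-6).
$$
Let $\delta$ be the determinant of the matrix of conjugates of this basis. Then $|\delta|\ge|\disc f|^{1/2}/[\cA+\cA\beta:\cA]$.

We expand $\delta$ by Laplace's rule along the columns involving $\beta$, of which there are at least two. Each term is a product of conjugates of $\beta$ and two generalised Vandermonde determinants, on complementary sets of roots. Each of these determinants is an ordinary Vandermonde determinant times a polynomial with bounded coefficients. If an infinite point meets the two sets in $k'$ and $k''$ indices, then
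$$
\binom{k'}2+\binom{k''}2=\binom{k_P}2-k'k''\ge\binom{k_P}2-\Big\lfloor\frac{k_P^2}4\Big\rfloor .
$$
By \eqref{eq:disc}, we obtain $\delta\ll T^{-m}|\disc f|^{1/2}\prod_{\cK_\infty}2^{\lfloor k_P^2/4\rfloor}$. Lemma \ref{lem:cyclic} now yields $\prod_{\cK}N_P^{\lfloor k_P^2/4\rfloor}\gg T^m$. The result follows, because $\binom{k+1}2\ge1+2\lfloor k^2/4\rfloor$ for $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly} for $n\ge5$]
Consider the convex function
$$
\Theta(q)=q+\max_{0\le j\le n}\Big(\frac jn\Big(\binom{n+1}2-3q\Big)+u_j\Big).
$$
We combine \eqref{eq:cells}, \eqref{eq:cellsize} and Lemma \ref{lem:clifford}. If $q\ge m$, the inequality $s\ge3q$ bounds the total exponent by $\Theta(q)$. If $q\le m$, the inequality $s\ge q+2m$ bounds it by $\Theta(m)$. So it is enough to show that $\Theta(m)$ and $\Theta(n^2/4)$ are at most $\theta$.

For $n=5$ we have $(u_0,\dots,u_5)=(0,6,9,9,6,0)/5$, so that
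$$
5\Theta(q)=\max(5q,\ 21+2q,\ 39-q,\ 54-4q,\ 66-7q,\ 75-10q).
$$
Hence $\Theta(25/4)<7$ and $\Theta(4+2\tau)\le\max(7,\frac{38}5-\tau)$.

For $n\ge6$ we may take $\tau=0$. We use $u_j\le j(n-j)(n+2)/(4n)$ and maximise over real $j\le n$. This gives $\Theta(n^2/4)\le n^2/4+1\le\nu+1$, and
$$
\Theta(2n-6)\le\nu+11-2n+\frac{\max(0,24n-n^2-72)^2}{16n(n+2)} .
$$
The last fraction is less than $2$ for $n=6$, less than $3$ for $n=7$, and at most $72^2/1280<5$ for $n\ge8$. Thus $\Theta(2n-6)\le\nu+1$.
\end{proof}

For $n=4$ this argument would lose a factor $T$. We recover it by showing that the singularities tend to lie on a line of small height, which improves \eqref{eq:cells}.

\begin{lemma}\label{lem:quartic}
Let $n=4$. Then $s\ge6$, and the non-empty cells with a given value of $s$ satisfy
$\sum Q^{-1}\ll T^{2s/3-3-2\tau+\eps}$.
\end{lemma}

\begin{proof}
For $\xi\in K$, let $[\xi]=\sum\xi_i/f'(\alpha_i)$ be the coefficient of $\alpha^3$ in $\xi$. Put $\ell(x)=[\beta]x-[\alpha\beta]$, so that $[\ell(\alpha)\beta]=0$. Admissibility gives $[\beta]\ne0$. Write $\ell=\gamma\ell_0$ with $\ell_0\in\ZZ[x]$ primitive, and let $E$ be the denominator of $\gamma\in\QQ$. Let $M_0$ and $M_\infty$ be the products of $N_P^{k_P-1}$ over $\cK_0$ and $\cK_\infty$. Let $F$ be the product of $N_P$ over the points of $\cK_0$ which are not on $\ell_0=0$ or its strict transforms. We claim that
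\begin{equation}\label{eq:line}
E^2F\le M_0^2 .
\end{equation}

We prove this one prime at a time, working over $\ZZ_{(p)}$ and using only that $\beta\in S$. Suppose that a point of $\cK_0$ with $k_P=4$ lies on $\ell_0=0$. After a translation we may take $\ell_0=x$, and then $f\in(p,x)^4$. Replacing $\alpha$ by $\alpha/p$ carries out the first blow-up. It multiplies $\gamma$ by $p^3$, divides $M_0$ by $p^3$ and leaves $F$ unchanged. So we may assume that $k_P\le3$ on $\ell_0=0$.

Let $\mathcal M=(\cA+\cA\beta)/\cA$. The image of the map $[\,\cdot\,]\colon\mathcal M\to\QQ/\ZZ$ is cyclic, of order $E'\ge E$. Its kernel has order $d=\#\mathcal M/E'$ and contains $\ell_0(\alpha)\beta$. Thus $\ell_0$ kills $d\mathcal M$, which has order at least $E'/d$. The kernel and cokernel of $\ell_0$ on $\mathcal M$ have the same order, so
$$
E^2\le\#\mathcal M\cdot\#(\mathcal M/\ell_0\mathcal M).
$$
By \eqref{eq:prox}, the numbers $k_P-1$ for $P\in\cK_0$ also satisfy the proximity inequalities. By \cite[Thm.~2.1]{Lip2}, some ideal of $\ZZ[x]$ therefore generates the ideal sheaf of $\sum(k_P-1)E_P$. This ideal maps into the conductor, so it kills the cyclic module $\mathcal M$. Restricting it to the regular curve $\ell_0=0$, we see that $\#(\mathcal M/\ell_0\mathcal M)$ is at most the product of $N_P^{k_P-1}$ over the points of $\cK_0$ on this curve. Lemma \ref{lem:cyclic} bounds $\#\mathcal M$. Now $\lfloor k^2/4\rfloor=k-1$ for $k=2,3$, while $\lfloor k^2/4\rfloor+1\le2(k-1)$ for $k=2,3,4$. This proves \eqref{eq:line}.

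At infinity, put $\|c_0x-c_1\|=\max(|c_0|,|c_1|/T)$. We estimate $[\beta]$, $[\alpha\beta]$ and $\ell(\alpha_j)=\sum_{i\ne j}\beta_i(\alpha_j-\alpha_i)/f'(\alpha_i)$ term by term, and find that
$$
\|\ell\|\ll T^{-2-\tau}M_\infty,\qquad\ell(\alpha_j)\ll T^{-2-\tau}M_\infty r_j .
$$
Define $G\gg1$ by $\|\ell\|=T^{-2-\tau}M_\infty/G$. Let $x_0$ be the point of $[-2T,2T]$ nearest to the root of $\ell_0$. Then $\alpha_j-x_0\ll|\ell(\alpha_j)|/\|\ell\|\ll Gr_j$ for every $j$. Label the roots so that $r_{12}$ is least. Then $\alpha_2-\alpha_1\ll r_2$, and $\alpha_3-\alpha_j\ll r_3$ for some $j\ne3$ with $r_j\le r_3$. We use these two conditions, together with those on $\alpha_1-x_0$ and $\alpha_4-x_0$, and compare volumes as before. For given $\ell_0$, $G$ and $\cK_\infty$, this shows that only $O(G^2)$ boxes occur.

Let $H=\|\ell_0\|$, so that $1\le H\le E\|\ell\|$. There are $O(TH^2)$ choices for $\ell_0$. By Lemma \ref{lem:clusters}, the cells with given $F,G,H$ therefore satisfy $\sum Q^{-1}\ll T^{1+\eps}FG^2H^2$. Finally, \eqref{eq:line} and the inequality $\binom{k+1}2\ge3(k-1)$ give
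$$
1\ll FG^2H^2\ll T^{-4-2\tau}(M_0M_\infty)^2\le T^{2s/3-4-2\tau}.
$$
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly} for $n=4$]
By \eqref{eq:cells} and Lemma \ref{lem:quartic}, the weighted number of cells is $O(T^{c+\eps})$, where $c=\min(q,2s/3-3-2\tau)$. We must show that $c-\mu_1-\dots-\mu_j\le5-\tau$ for each $j$. For $j\le1$ the left side is at most $4$, since $c\le q\le4$ and $\mu_1\ge q-4$. We have $(u_2,u_3,u_4)=(5/4,1,0)$. Averaging the two bounds for $c$ and using $q\le s/3$, we get $c\le s/2-3/2-\tau$. So $j=2$ gives at most $19/4-\tau$. For $j=3$ and $j=4$, the second bound for $c$ gives $11/2-2\tau-s/12$ and $7-2\tau-s/3$. Both are at most $5-\tau$, because $s\ge6$.
\end{proof}

\end{document}
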